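\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eit}{e^{it\Delta}}

\begin{document}

\title[Divergence sets near the exponent $n/4$]{The dimension of Schr\"odinger divergence sets near the exponent $n/4$}
\author{Claude}
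\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\al_n(s)$ be the supremum of the Hausdorff dimensions of the sets on which $\eit f$ fails to converge to $f\in H^s(\R^n)$. For every odd $n\ge3$ we determine $\al_n(s)$ on an interval to the left of $n/4$, whose length tends to $1/4$ as $n\to\infty$. In particular $\al_3(s)=9/2-4s$ for $s$ slightly below $3/4$. We also improve the bound of Du and Zhang in all dimensions. The proof uses entropy along paths of wave packets and an addition theorem for sets of scales.
\end{abstract}

\maketitle

\section{Introduction}

For $f\in H^s(\R^n)$ let
$$
\eit f(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi+t|\xi|^2)}\widehat f(\xi)\,d\xi
$$
be the free Schr\"odinger evolution, understood as a pointwise limit of truncated integrals. Carleson \cite{C} asked for which $s$ it converges to $f$ almost everywhere as $t\to0$. The threshold is $\frac n{2(n+1)}$. This is due to Carleson and Dahlberg--Kenig \cite{DK} for $n=1$. In higher dimensions necessity was shown by Bourgain \cite{B}, and sufficiency by Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ}. The endpoint is treated in the recent preprints \cite{OAI}.

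We study the finer problem of Sj\"ogren and Sj\"olin \cite{SS}, which is to find
$$
\al_n(s):=\sup_{f\in H^s(\R^n)}\dim_H\Big\{x:\lim_{t\to0}\eit f(x)\ne f(x)\Big\}.
$$
It is known that $\al_n(s)=n-2s$ for $\frac n4\le s\le\frac n2$ \cite{BBCR,Z}. In the remaining range $\frac n{2(n+1)}<s<\frac n4$ the successive upper bounds are
$$
\al_n(s)\le
\begin{cases}
n+1-(2+\frac2{n+1})s &\text{(Du--Guth--Li--Zhang \cite{DGLZ})},\\
n+1-(2+\frac2{n})s &\text{(Du--Zhang \cite{DZ})},\\
4-6s\quad\text{if }n=2 &\text{(Zhao--Zhao \cite{ZZ})}.
\end{cases}
$$
The last one is sharp, by an example of Luc\`a and Ponce-Vanegas \cite{LP}. The best lower bounds in higher dimensions are those of Eceizabarrena and Ponce-Vanegas \cite{EP}, which build on \cite{LP} and on Du \cite{D}. Our main result is that in odd dimensions these lower bounds give the exact answer near $n/4$.

\begin{theorem}\label{thm-odd}
Let $n\ge3$ be odd. There is $\delta_n>0$ such that
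$$
\al_n(s)=n-2s+\frac{2(n-4s)}{n+1},\qquad \frac n4-\delta_n<s\le\frac n4 .
$$
One can take $\delta_n\ge\frac{n+1}{4(n+5)}-Cn^{-2}$, with $C$ an absolute constant.
\end{theorem}

The lower bound is the case $m=(n-3)/2$ of \cite[Theorem 1.1]{EP}: if $n$ is odd, $\frac n2\le\al\le\frac{n+1}2$ and $s<\frac{n-\al}2+\frac{2\al-n}{n+5}$, then some $f\in H^s$ diverges on a set of positive $\al$-dimensional Hausdorff measure. On the way to the upper bound we obtain an estimate valid in every dimension.

\begin{theorem}\label{thm-all}
Let $n\ge2$ and $0<s<n/4$. For every integer $1\le k\le n$,
$$
\al_n(s)\le n-2s+\frac1k\max\{n-4s,\ k-2s\}.
$$
\end{theorem}

The case $k=n$ is the bound of \cite{DZ}, and $k=n-1$ is strictly better throughout $\frac n{2(n+1)}<s<\frac n4$. With the best $k$, Theorem \ref{thm-all} agrees with \cite[Theorem 1.1]{EP} in this range when $n=2,4$, and whenever its right side is at least $n-\lfloor\frac{n-1}3\rfloor$. It does not imply Theorem \ref{thm-odd}. For $n=3$ and $s$ near $3/4$ it gives $6-6s$, while the true value is $9/2-4s$.

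\begin{remark}
One would like to know whether the lower bounds of \cite{EP} are sharp for all $n$ and $s$. We do not settle this. For $n=3$ the range $\frac12<s\le\frac34-\delta_3$ stays open, and our $\delta_3$ is very small. For even $n\ge6$ a gap remains near $n/4$. Heuristically, closing the gaps should require counting lattice points near a paraboloid more precisely than convexity alone allows, and our argument uses no such information.
\end{remark}

Both upper bounds come from maximal estimates for fractal measures.

\begin{definition}
A probability measure $\mu$ on the unit ball of $\R^n$ is $\al$-dimensional if $\mu(B(x,r))\le C_\mu r^\al$ for all $x$ and $r>0$.
\end{definition}

\begin{lemma}[Luc\`a--Rogers {\cite[Lemma 7.1]{LR}}]\label{lem-LR}
Let $\al_0\ge n-2s$. Suppose that $\|\sup_{0<t<1}|\eit f|\|_{L^1(\mu)}\le C_\mu\|f\|_{H^s}$ for all $\al>\al_0$ and all $\al$-dimensional $\mu$. Then $\al_n(s)\le\al_0$.
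\end{lemma}

Let $\mu_R$ be $R^\al$ times the dilate of $\mu$ by $R$, and let $\lessapprox$ denote inequality up to a factor $C_\e R^\e$ for every $\e>0$. As in \cite[Section 1]{DGLZ}, time localization \cite[Lemma 2.3]{L} and rescaling give the estimate in Lemma \ref{lem-LR} for $2s>n-\al+\ga_0$, provided that
\begin{equation}\label{max}
\big\|\sup_{0<t<R}|\eit f|\big\|_{L^2(\mu_R)}^2\lessapprox R^{\ga_0}\|f\|_2^2
\quad\text{whenever }\operatorname{supp}\widehat f\subset\{|\xi|\sim1\}.
\end{equation}
Above each unit cube $q\subset\R^n$, select the unit space-time cube on which the solution is largest and give it the weight $\mu_R(q)$. Cut $\widehat f$ into unit cubes and change variables affinely. Then \eqref{max}, and with it Theorems \ref{thm-odd} and \ref{thm-all}, follows from the next result.

\begin{theorem}\label{thm-w}
Let $n/2<\al\le n$ and
$$
u(x,t)=\int_{[0,1)^n}e^{i(x\cdot\xi-t|\xi|^2/2)}g(\xi)\,d\xi,\qquad\|g\|_2=1 .
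$$
Let $w\ge0$ be a finitely supported weight on $\Z^{n+1}\cap\{0\le t<R\}$ with $w(B(p,r))\le r^\al$ for all $p$ and $r\ge1$. Then
\begin{equation}\label{weighted}
\sum_p w(p)\sup_{p+[0,1]^{n+1}}|u|^2\lessapprox R^{\ga_0}
\end{equation}
in each of the following cases.
\begin{enumerate}
\item[(A)] $\ga_0=\max\{\frac{2\al-n}{k+2},\frac{\al-n+k}{k+1}\}$ for an integer $1\le k\le n$.
\item[(B)] $n=2j-1\ge3$, $\al<\frac n2+c_n$ and $\ga_0=\frac{2\al-n}{j+2}$. Here $c_n\in(0,\frac12)$ depends only on $n$, and $c_n\ge\frac12-Cn^{-2}$.
\end{enumerate}
\end{theorem}

The framework is that of the planar paper \cite{ZZ}. Paths of wave packets, a two-parameter family of tubes, the transfer of gains between tubes of equal width, and the use of an addition theorem on sets of scales all appear there. The geometric input of \cite{ZZ} is the planar theorem of Ren and Wang \cite{RW}. We replace it by an elementary statement valid in all dimensions, Lemma \ref{lem-sat}. At most pairs of scales, position, time and direction are nearly independent, and this forces the position to be equidistributed along the directions that branch. The lemma is in the spirit of the work of Hochman \cite{H}, Orponen \cite{O} and Wu \cite{W}. Case (B) needs a further argument. If fewer than $j$ directions branch, then energy is lost at small scales, and we show that this loss is never recovered.

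Section \ref{sec-paths} constructs a random path of wave packets. In Section \ref{sec-scales} we state the inequalities that such a path satisfies and deduce Theorem \ref{thm-w}. These inequalities are proved in Section \ref{sec-entropy}.

\section{Paths of wave packets}\label{sec-paths}

Choose, in this order, a small $\e>0$, a large integer $K_1$, a large power $K=K_1^M$, and a large integer $J$. We may assume $R=K^{2J}$. Logarithms and entropies are to base $K$. Implicit constants depend only on $n$. We write $[x]_z$ for the $K$-adic cube of side $K^z$ containing $x$, and $P_V$ for orthogonal projection onto $V$.

Let $\theta\subset[0,1)^n$ be a $K$-adic cube of side $K^{-y}$ with lower corner $c$. We identify its children with digits in $\{0,\dots,K-1\}^n$. If $\Om$ is $\theta$ or a set of its children, let $u_\Om$ be the part of $u$ with frequencies in $\Om$. For $p=(x,t)$ put
$$
E_\Om(p)=\sup_{(x',t')}|u_\Om(x',t')|^2\big(1+K^{-y}|x-x'-(t-t')c|+K^{-2y}|t-t'|\big)^{-n-2}.
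$$
A \emph{cell} of $\theta$ is a set on which $[t]_{2y}$ and $[x-tc]_{y+1}$ are constant. For a child $\theta'$, the function $E_{\theta'}$, defined at its own level $y+1$, is constant up to a bounded factor on each cell of $\theta$. The following lemma is a variant of the broad--narrow decomposition of Bourgain and Guth \cite{BG}.

\begin{lemma}\label{lem-step}
Let $\Delta$ be a cell of $\theta$, with $u_\theta\ne0$. There are $K^{O(\e)}$ nonempty sets $\Om$ of children, each with a subspace $V=V(\Om)\subset\R^n$ and a number $e(\Om)>0$, and there is an assignment $p\mapsto\Om(p)$ on $\Delta$, with the following properties.
\begin{enumerate}
\item[(i)] $E_{\theta'}\sim e(\Om)$ on $\Delta$ for all $\theta'\in\Om$.
\item[(ii)] If $\Pi\subset\Om$ and $\#\Pi\ge K^{-\e}\#\Om$, then every unit vector of $V$ has the form $\sum_{i=0}^n\la_i(d_i-d_i')+O(1/K_1)$ with $d_i,d_i'\in\Pi$ and $|\la_i|\le1/K_1$.
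\item[(iii)] If the points $p_a=(x_a,t_a)\in\Delta$ are assigned to $\Om$, and the vectors $P_V(x_a-t_ac)$ lie in distinct $K^y$-cubes of $V$, then
$$
\sum_aE_\theta(p_a)\le K^{\dim V+O(\e)}\,\#\Om\cdot e(\Om).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By parabolic rescaling assume $y=0$ and $\Delta=[0,K)^n\times[0,1)$. Discard the children for which $E_{\theta'}(0)$ is below $K^{-2n}$ times the largest such value. Sort the rest dyadically by $E_{\theta'}(0)$, which gives (i).

We subdivide each class as follows. Suppose that a set of digits lies within $K_1^{n-m}$ of an affine $m$-plane; initially $m=n$. As long as a fraction $K^{-\e}$ of the current set lies within $K_1^{n-m+1}$ of an affine $(m-1)$-plane, remove that part and treat it separately with $m-1$ in place of $m$. This stops after $O(K^\e\ln K)$ removals. What is left, if anything, is a set $\Om$, and $V$ is the direction of the $m$-plane. This produces $K^{O(\e)}$ sets in all. For $\Pi$ as in (ii), $P_V\Pi$ has width at least $K_1^{n-m+1}$ in every direction of $V$. So the convex hull of $P_V(\Pi-\Pi)$ contains the ball of that radius in $V$, and (ii) follows from Carath\'eodory's theorem.

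By the triangle inequality, each $p\in\Delta$ has an $\Om$ with $E_\theta(p)\le K^{O(\e)}(E_\Om(p)+e(\Om))$. This defines $\Om(p)$. Put $A=\#\Om\cdot e(\Om)$. In (iii) there are $O(K^m)$ points $p_a$, and by Cauchy--Schwarz the points at distance at least $K$ from $p_a$ contribute $O(A)$ to $E_\Om(p_a)$. The weight $(1+|b|)^{-n-2}$ is summable over $b\in\Z^{n+1}$, so it suffices to show that
\begin{equation}\label{plate}
\sum_a\sup_{p_a+b+[0,1]^{n+1}}|u_\Om|^2\le K^{m+O(\e)}A\qquad\text{for }|b|\lesssim K .
\end{equation}
Let $\varphi$ be a Schwartz function with spectrum in the unit ball and $|\varphi|\gtrsim1$ on a large ball, and let $F_t=\varphi(\cdot/K)u_\Om(\cdot,t)$. Orthogonality gives $\|F_t\|_2^2\lesssim K^nA(1+|t|/K)^{n+2}$. The spectrum of $F_t$ is bounded and lies within $O(K_1^n/K)$ of a translate of $V$. By Bernstein's inequality,
$$
\sum_q\sup_{q+V^\perp}|F_t|^2\lesssim(K_1^n/K)^{n-m}\|F_t\|_2^2,
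$$
where $q$ runs over the unit cubes of $V$. Finally $u_\Om(x,\cdot)$ has bounded spectrum, so $|u_\Om(x,t)|^2\lesssim\int|u_\Om(x,t')|^2(1+|t-t'|)^{-10n}dt'$. This proves \eqref{plate}.
\end{proof}

Let $\theta_0=[0,1)^n$ and $S=\sum_pw(p)E_{\theta_0}(p)$, which controls the left side of \eqref{weighted}. Choose $p=(x,t)$ with probability $w(p)E_{\theta_0}(p)/S$. Given $p$ and $\theta_y$, let $\Om_y$ be the set assigned to $p$ by Lemma \ref{lem-step}, and choose $\theta_{y+1}$ uniformly from $\Om_y$. Stop at $\theta_J$, and call the resulting law $\nu_0$. Let $\xi_y$ be the corner of $\theta_y$, and put $\xi_y=\xi:=\xi_J$ for $J\le y\le\infty$. Let $t_r$ be $t$ rounded down to a multiple of $K^{r-3}$.

We now make the branching pattern deterministic. Let $\mathcal Y$ consist of $\infty$ and the multiples of $\lceil\e^2J\rceil$ in $[0,J]$. For $y\in\mathcal Y$ put
$$
\cB_y(r)=\big(\xi_y,t_r,[x-t\xi_y]_{r-y}\big)\quad(y<\infty),\qquad
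\cB_\infty(r)=\big(\xi,t_r,[x-t\xi]_{\lceil r/2\rceil}\big).
$$
Each of these is a filtration as $r$ decreases. For $0\le r<2J$ let $\chi_y(r)=1$ if the observed value of $t_r$ has $\nu_0$-probability at most $K^{-\e}$ given $\cB_y(r+1)$, and let $\chi_y(r)=0$ otherwise. Let $V_y$ be the point nearest to $V(\Om_y)$ in a fixed $K_1^{-1}$-net of its Grassmannian.

Since $M$ is large, the list of all $V_y$ and $\chi_y(r)$ takes at most $K^{\e^{10}J}$ values. Let $\nu$ be $\nu_0$ conditioned on the most likely value. From now on, probabilities and entropies refer to $\nu$. Taking the expectation of $\log\nu_0$ gives
\begin{equation}\label{gibbs}
\log S\le H(p,\xi)+\E\log w(p)+\E\log E_{\theta_0}(p)-\sum_{y<J}\E\log\#\Om_y+\e J .
\end{equation}

The relative entropy of $\nu$ with respect to $\nu_0$ is at most $\e^{10}J$. Expand it by the chain rule along each $\cB_y$, and along the filtration $(p,\xi_y)$. Call an index \emph{regular} if the step with that index contributes at most $\e^2$ in every one of these filtrations. All but $O(\e J)$ indices are regular. By the data processing inequality:
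\begin{equation}\label{rare}
\parbox{0.85\textwidth}{at a regular step, an event determined by that step and having conditional $\nu_0$-probability $O(K^{-\e})$ has $\nu$-probability $O(\e)$.}
\end{equation}

\section{Inequalities between scales and proof of Theorem \ref{thm-w}}\label{sec-scales}

The next proposition contains all that we use about the random path. Two subspaces are \emph{$\e$-orthogonal} if $|v\cdot v'|\le\e$ for all their unit vectors $v,v'$.

\begin{proposition}\label{prop}
There are subspaces $C_y\subset V_y\subset\R^n$ for $0\le y<J$, numbers $Y(r)\in\Z\cup\{\infty\}$ for $0\le r<2J$, and a function $\La$ on $\{0,\dots,2J\}$ such that, with $\cT=\{r:Y(r)=\infty\}$,
$$
\La(0)\le0,\qquad \La(2J)\ge\log S-O(\e J),\qquad -n\le\La(r+1)-\La(r)\le1_{\cT}(r).
$$
There is also a set $\cE$ of triples in which each value of each coordinate occurs at most $J^{1/3}$ times. Call $(y,z,r)\notin\cE$ \emph{linked} if $0\le y\le\min\{z,Y(r)\}$ and $r-y-z\in\{0,1\}$. Then the following hold.
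\begin{enumerate}
\item[(a)] If $(y,z,r)$ is linked and $z<J$, then $V_y$ and $C_z$ are $\e$-orthogonal.
\item[(b)] For $z<J$ let $G_z=\{0\le y<z:y\le Y(y+z)\}$ if $C_z\ne0$, and $G_z=[0,z)$ otherwise. Then
$$
\La(2z)\le(\al-n)z+\sum_{y<z}\dim C_y+\#G_z+O(\e J).
$$
\item[(c)] Let $\rho\le2J$ and $m=\lfloor\rho/2\rfloor$. There are subspaces $D_y$, $0\le y<m$, such that the unit vectors of $V_{y'}$ lie within $\e$ of $D_y$ whenever $(y',\rho-1-y,r)$ is linked and $r<\rho$. Moreover, for $0\le y_0\le m$,
$$
\La(\rho)+\sum_{y<m}(n-\dim C_y)+\sum_{y_0\le y<m}\dim D_y\le\al(\rho-y_0)+y_0+O(\e J).
$$
\end{enumerate}
\end{proposition}

Informally, $\La(r)$ is the energy gained up to time scale $K^r$, and $\cT$ is the set of scales at which time branches along a wave packet. The directions branch along $V_y$ at angle $K^{-y}$. The weight is equidistributed along $D_y$ at spatial scale $K^{\rho-y}$. At scale $K^y$ it either fills the directions in $C_y^\perp$ or loses energy.

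We also need a form of Mann's theorem \cite{M} that tolerates exceptions.

\begin{lemma}\label{lem-mann}
Let $N\ge1$ and $A,B\subset\{0,\dots,N\}$, with $0\in A$ and $N\in B$. Let $T$ be a set of nonnegative integers with $\#(T\cap[0,\ell))\ge\tau\ell$ for $1\le\ell\le N+1$, where $\tau>0$. Call $(a,b,t)\in A\times B\times T$ a collision if $b-a-t\in\{0,1\}$. If no element of $A$, $B$ or $T$ takes part in more than $D\ge1$ collisions, then
$$
\#A+\#B\le(1-\tau)N+O(D\sqrt N).
$$
\end{lemma}

\begin{proof}
Since $0\in T$, we have $\#(A\cap B)\le D$, so we may assume that $A$ and $B$ are disjoint. Starting from $0$, cut $[0,N]$ into blocks $[a,a')$. Here $a\in A$, $b$ is the first element of $B$ after $a$, and $a'$ is the first element of $A$ after $b$, or $N+1$ if there is none. Let $c$ be the number of collisions within the block that involve $a$ or $b$.

Put $\ell=a'-a$ and $T'=(T\cup(T+1))\cap[1,\ell)$. If $T$ misses a point of $[0,\ell)$, the first such point is in $T'$, and so $\#T'\ge\tau\ell$. Otherwise $\#T'=\ell-1$ and $c\ge1$. Send $t\in T'$ to $b-t$ if $t\le b-a$, and to $a+t$ if $t>b-a$. This map is injective into the block, and its value is outside $A\cup B$ unless it collides with $b$ or $a$. Hence the block has at least $\tau\ell-2c$ points outside $A\cup B$.

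There are $O(\sqrt N)$ blocks longer than $\sqrt N$, and each has $c\le2D$. Collisions in the other blocks have $t<\sqrt N$, so there are $O(D\sqrt N)$ of them.
\end{proof}

\subsection{Passing to a limit}
Suppose that \eqref{weighted} fails. Then there are $\ga'>\ga>\ga_0$ and examples with $\log S\ge2J\ga'$ along a sequence $\e\to0$, $J\to\infty$. Let $N$ maximize $\La(r)-\ga r$. Since $\La(r)\le r$, we have $\ga<1$ and $N\ge(\ga'-\ga)J$. From now on we divide all indices, and $\La$, by $N$. The symbols $|\cdot|$ and $\int$ refer to counting measure divided by $N$.

Along a subsequence, $\La$ converges uniformly on $[0,1]$ and $\cT\cap[0,1]$ converges in the Hausdorff metric. We keep the same names for the limits. The limit $\La$ has slope at most $1$, does not increase off $\cT$, and satisfies
\begin{equation}\label{top}
\La(1)\ge\ga,\qquad\La(1)-\La(r)\ge\ga(1-r).
\end{equation}

We may also assume that the sets $\{(y,v):y\le\frac12,\ v\in V_y,\ |v|=1\}$ converge to a compact set $\Gamma$, possibly empty. Let $U(y)$ be the span of all $v$ with $(y',v)\in\Gamma$ and $y'\le y$. For $1\le i\le n$ put
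$$
\si_i=\inf\big(\{y:\dim U(y)\ge i\}\cup\{\tfrac12\}\big).
$$
Choose a basis $v_1,\dots,v_n$ with $U(y)\subset\operatorname{span}(v_1,\dots,v_{i-1})$ for $y<\si_i$. When $\si_i<\frac12$, we take $v_i$ to be a limit of unit vectors of spaces $V_{y_i}$, with $y_i$ as close to $\si_i$ as we please. None of the conclusions below involves the basis, so we treat $y_i-\si_i$ as $o(1)$. Put $\om=\al-n/2$.

We first note that
\begin{equation}\label{diag}
C_y=0\ \text{ for all but $o(N)$ of the integers $y$ with $2y\in\cT$ or $2y+1\in\cT$}.
\end{equation}
Otherwise there is a set of such $y$, of positive density, for which $C_y$ contains a unit vector within $1/10$ of a fixed one. By the theorem of Roth and Varnavides \cite{V}, this set contains at least $cN^2$ progressions $y-h,y,y+h$, for some fixed $c>0$. Since $\#\cE=o(N^2)$, some triple $(y-h,y+h,r)$ is linked. This contradicts (a).

\begin{lemma}\label{lem-gain}
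Let $0\le b<\rho\le1$ and $\tau>0$. Suppose that $\La(\rho)-\La(\max\{r,b\})\ge\tau(\rho-r)$ for all $0\le r\le\rho$. Then for $0\le y_0\le\rho/2$,
$$
\La(\rho)+\tau\sum_i\Big(\frac\rho2-\si_i\Big)_+\le\om\rho-(\al-1)y_0+\sum_i(y_0-\si_i)_+ .
$$
\end{lemma}

\begin{proof}
Before the limit, $|\cT\cap[r,\rho)|\ge\tau(\rho-r)-o(1)$. Decrease $\tau$ slightly, and replace $\rho$ by the point of $[0,\rho]$ that maximizes $|\cT\cap[0,r)|-\tau r$. This moves $\rho$ by $o(1)$. In integer units, $T=\{\rho-1-r:r\in\cT,\ r<\rho\}$ now satisfies the density hypothesis of Lemma \ref{lem-mann}. Take the spaces $D_y$ from (c).

Use the inner product that makes $v_1,\dots,v_n$ orthonormal, and let $p_i(W)=|P_Wv_i|^2$. These functions are monotone in $W$, and $\sum_ip_i(W)=\dim W$. Also $\int_0^{\si_i}p_i(C_y)=o(1)$. Suppose $\si_i<\rho/2$. For a small $\eta>0$ and $0<\la<1-2\eta$, define subsets of $[y_i,\rho/2)$ by
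$$
A=\{y:p_i(C_y)>\la+\eta\}\cup\{y_i\},\qquad B=\{y:p_i(D_y)\le\la\}.
$$
Every $y\in A$ has $p_i(V_y)>\la+\eta$. So by (c), a collision $(y',y,t)$ forces $(y',\rho-1-y,\rho-1-t)\in\cE$.

Let $y^*=\max B$, or $y^*=y_i$ if $B$ is empty. Apply Lemma \ref{lem-mann} on $[y_i,y^*]$ with $D=J^{1/3}$. On $(y^*,\rho/2)$ the set $B$ is empty, and by \eqref{diag} the set $A$ misses a fraction $\tau$ of this interval, up to $o(1)$. Thus $|A|+|B|\le(1-\tau)(\rho/2-\si_i)+o(1)$. Integrating in $\la$ and letting $\eta\to0$, we get
$$
\int_{\si_i}^{\rho/2}\big(p_i(D_y)-p_i(C_y)\big)\ge\tau\Big(\frac\rho2-\si_i\Big)-o(1).
$$
Omitting the terms $p_i(D_y)$ with $y<y_0$ costs at most $(y_0-\si_i)_+$. Sum over $i$ and insert the result in (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-w}, case (A)]
By \eqref{top}, Lemma \ref{lem-gain} applies with $b=0$, $\rho=1$, $\tau=\ga$ and $y_0=\si_k$. For $i<k$ we have $\ga(\frac12-\si_i)-(y_0-\si_i)\ge\frac\ga2-y_0$. Hence
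$$
(k+2-2y_0)\ga\le2\al-n-2(\al-k)y_0 .
$$
Both sides are affine in $y_0\in[0,\frac12]$, and the inequality fails at both endpoints because $\ga>\ga_0$. This is a contradiction.
\end{proof}

\subsection{Odd dimensions}
Let $n=2j-1$ and $\al<j$. We need three lemmas. The first says that a deficit in $\La$ cannot be made up quickly.

\begin{lemma}\label{lem-persist}
Let $1\le k\le n$, $\Sigma=\si_1+\dots+\si_k$ and $\ga_k=2\om/(k+2)$. Suppose that $\La(b)\le-\la\le0$ and $0<g\le kb/2-\Sigma$. Then for $b\le\rho\le1$,
$$
\La(\rho)\le\phi(\rho):=\ga_k(\rho+\Sigma)-(\la+\ga_k\Sigma)e^{-\rho/g}.
$$
\end{lemma}

\begin{proof}
The function $\phi$ is concave and increasing, with $\phi(0)=-\la$. It satisfies $\phi(\rho)+\phi'(\rho)(k\rho/2-\Sigma)\ge\om\rho$ for $\rho\ge b$. Suppose that $\La-\phi$ has a positive maximum on $[b,1]$, attained at $\rho$. Then $\rho>b$, and for $0\le r\le\rho$,
$$
\La(\rho)-\La(\max\{r,b\})\ge\phi(\rho)-\phi(r)\ge\phi'(\rho)(\rho-r).
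$$
Lemma \ref{lem-gain} with $y_0=0$ gives $\La(\rho)+\phi'(\rho)(k\rho/2-\Sigma)\le\om\rho$. So $\La(\rho)\le\phi(\rho)$, a contradiction.
\end{proof}

The second lemma produces a deficit when the directions span too small a space.

\begin{lemma}\label{lem-narrow}
Let $2\le k\le j$, $\si_k>0$ and $m_k=n-\al-k+1$. If $k=2$, assume $m_k\ge\frac14$. Then $\La(b)\le-m_k\si_k/8$ for some $b$ with $\max\{2\si_1,\si_k/4\}\le b\le2\si_k$.
\end{lemma}

\begin{proof}
For $y<\si_k-o(1)$ the spaces $V_y$ lie within $o(1)$ of a fixed $(k-1)$-dimensional space. Let $z$ be the last such index with $C_z\ne0$, or $z=0$ if there is none. By (a), $V_y$ is $\e$-orthogonal to $C_z$ for almost all $y\in G_z$, and then $\dim C_y\le k-2$. So $\dim C_y+1_{G_z}(y)\le k-1$ for almost all $y<z$. Applying (b) at $z$ and at $\si_k$, we obtain in the limit
$$
\La(2z)\le-m_kz,\qquad\La(2\si_k)\le-m_k\si_k-(k-2)\si_k+(k-1)z .
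$$
If $z\ge\si_k/8$, then also $z\ge\si_1$, and we take $b=2z$. Otherwise we take $b=2\si_k$.
\end{proof}

The third lemma says that time branching at a small scale, which might repair a deficit, creates a new one.

\begin{lemma}\label{lem-early}
Let $\rho\in\cT$ and $0<5\rho\le\si_{j+1}$. There is $z\in[\rho,4\rho]$ such that
$$
\La(2z)\le
\begin{cases}
(\om-\frac{j-2}2)z&\text{if }j\ge3,\\
\om z-\rho/200&\text{if }j=2\text{ and }\rho\ge9\si_2.
\end{cases}
$$
\end{lemma}

\begin{proof}
Put $Q(z)=\int_0^z\dim C_y+|G_z|$. By (b), we need $Q(z)\le\frac{j+1}2z$ in the first case and $Q(z)\le\frac32z-\frac\rho{200}$ in the second, up to $o(1)$. The spaces $V_y$ with $y\le4\rho$ lie within $o(1)$ of a fixed $j$-dimensional space $U$. By (a), $C_y$ and $C_{\rho-y}$ are $\e$-orthogonal for almost all $y\le\rho$, so their dimensions add up to at most $j$.

Let $j\ge3$, and let $z$ be the first point of $[\rho,2\rho]$ with $C_z\ne0$. If $y$ and $\rho-y$ both lie in $G_z$, then, apart from negligible exceptions, $C_y$ and $C_{\rho-y}$ are also $\e$-orthogonal to $C_z$. Their dimensions then add up to at most $j-1$. Therefore $Q(z)\le\frac{j+1}2\rho+(z-\rho)$, which suffices. If there is no such point, then $Q(2\rho)\le\frac j2\rho+2\rho\le(j+1)\rho$.

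Let $j=2$. The orthonormal bases $e_1,e_2$ of $U$ with $|v_a\cdot e_a|^2>\frac12$ for $a=1,2$ form a nonempty open set. Choose one whose two diagonals carry no mass for a weak limit of the distribution of the lines among the $C_y$, $y\le 4\rho$. For a small $\eta>0$ let
$$
S_a=\{y:|P_{C_y}e_a|^2>\tfrac12+\eta\}.
$$
On $[0,4\rho]$ we have $\dim C_y\le1_{S_1}(y)+1_{S_2}(y)$ outside a set whose measure tends to $0$ with $\eta$, and we ignore this set. Two spaces that both satisfy the inequality defining $S_a$ are not $\e$-orthogonal, and $V_{y_a}$ satisfies this inequality too. In particular $|S_a\cap[0,\rho]|\le\rho/2$.

Put $h=\rho/8$. Call $z$ \emph{dense} for $a$ if $|S_a\cap[z,z+\ell)|\ge\ell/8$ for all $\ell\le h$. Let $z$ be the first point of $[\rho,4\rho]$ that is dense for some $a$, or $z=4\rho$ if there is none. Cover $[\rho,z)$ greedily by intervals on which density fails. This gives $|S_a\cap[\rho,z)|\le\min\{z-\rho,(z-\rho+h)/8\}$, and hence
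\begin{equation}\label{half}
|S_a\cap[0,z)|\le z/2+h/14,\qquad a=1,2.
\end{equation}
If no point is dense, then $Q(z)\le\rho+(3\rho+h)/4+4\rho\le\frac32z-\frac\rho5$. If $|G_z|\le\rho/4$, the same bound follows from \eqref{half}.

In the remaining case $z$ is dense for some $a$, and $y^*=\max G_z$ satisfies $y^*-y_a\ge h$. Apply Lemma \ref{lem-mann} on $[y_a,y^*]$ with
$$
A=S_a\cup\{y_a\},\qquad B=G_z,\qquad T=(S_a-z)\cap[0,h),\qquad\tau=\frac h{8(y^*-y_a)}-o(1).
$$
A collision $(y,y',t)$ has $y\le y'\le Y(z+y')$, so by (a) it forces $(y,z+t,z+y')\in\cE$. The case $t=0$ also shows that $S_a$ and $G_z$ are almost disjoint outside $[y_a,y^*]$. Thus $|S_a\cap[0,z)|+|G_z|\le z-h/8$. Adding \eqref{half} for the other index gives $Q(z)\le\frac32z-\frac{3h}{56}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-w}, case (B)]
Let $\Sigma=\si_1+\dots+\si_j$. We have $\ga>\ga_0=2\om/(j+2)$. So Lemma \ref{lem-gain} with $b=0$, $\rho=1$, $\tau=\ga$ and $y_0=0$ gives $\sum_i(\frac12-\si_i)<\frac j2$. Consequently
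\begin{equation}\label{late}
\si_j>0,\qquad\Sigma+\si_{j+1}>\tfrac12 .
\end{equation}
By Lemma \ref{lem-persist} with $k=j$, we reach the contradiction $\La(1)\le\ga_0$ once we find $b\le1$ with
\begin{equation}\label{goal}
g:=jb/2-\Sigma>0,\qquad-\La(b)\ge\ga_0\Sigma\,(e^{1/g}-1).
\end{equation}

If $\si_{j+1}>\frac15$, a deficit at a point $b_0>0$ can be \emph{moved} to a point $b\ge\frac1{25}$, as follows. If $\cT$ misses $[b_0,\frac1{25}]$, take $b=\max\{b_0,\frac1{25}\}$, so that $\La(b)\le\La(b_0)$. Otherwise apply Lemma \ref{lem-early} to the last point $\rho$ of $\cT$ in this interval, and take $b=\max\{2z,\frac1{25}\}$, so that $\La(b)\le\La(2z)$.

\emph{Small $\om$.} Let $\om\le\frac14$ and $\si=\si_j$. Lemma \ref{lem-narrow} gives $b_1\in[2\si_1,2\si]$ with $\La(b_1)\le-\si/32$. Since $\La$ has slope at most $1$ and $\La(1)>0$, the point $b_2=b_1+\si/64$ is less than $1$, and $\La(b_2)\le-\si/64$. Lemma \ref{lem-persist} with $k=1$ and $g=\si/128$ gives
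$$
\La(\rho)\le\om\rho-\frac\si{64}e^{-128\rho/\si},\qquad b_2\le\rho\le1 .
$$
Taking $\rho=1$ shows that $\si\to0$ as $\om\to0$. So if $\om$ is small in terms of $n$, then $\Sigma\le10^{-3}$, and $\si_{j+1}>\frac15$ by \eqref{late}. Taking $\rho=9\si$ gives $\La(9\si)\le-c\si$ with $c>0$ absolute. Move this deficit. We obtain $b\ge\frac1{25}$ with $\La(b)\le-c'\si$, where $c'>0$ is absolute. Since $g\ge\frac1{50}$ and $\ga_0\Sigma\le2\om\si$, \eqref{goal} holds for small $\om$. Thus $c_n>0$.

\emph{Large $j$.} Let $\la=\frac18\max_{2\le k\le j}m_k\si_k$, and note that $m_k=(j-k)+(j-\al)$. Lemma \ref{lem-narrow} gives $b_0\ge2\la/j$ with $\La(b_0)\le-\la$. In particular $\la\le1$. By the definition of $\la$,
$$
\Sigma-\si_j\le C\la\ln j,\qquad\si_j\le8\la/(j-\al),
$$
where $C$ denotes absolute constants. Also $\ga_0\le1/j$.

If $\la\ge j^{-1/2}$, take $b=b_0+\la/2$. Then $\La(b)\le-\la/2$, $g\ge1$ and $\ga_0\Sigma\le Cj^{-1}\ln j$, so \eqref{goal} holds. If $\la<j^{-1/2}$, then $\Sigma\le\si_j+\frac1{10}$, and \eqref{late} gives $\si_{j+1}>\frac15$. Moving the deficit gives $b\ge\frac1{25}$ with
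$$
-\La(b)\ge\min\{\la,(j-3)b_0/2\}\ge\la/2 .
$$
Now $g\ge j/100$, so the last expression in \eqref{goal} is at most $Cj^{-2}\la\big((j-\al)^{-1}+\ln j\big)$. This is less than $\la/2$ when $j$ is large and $j-\al$ exceeds a large multiple of $j^{-2}$. Thus $c_n\ge\frac12-Cn^{-2}$.
\end{proof}

\section{Entropy estimates}\label{sec-entropy}

We return to integer indices and to the measure $\nu$ of Section \ref{sec-paths}. Put $L=\lceil J^{1/20}\rceil$. Let $\Theta$ be uniform in $[0,K^{3J})^n$ and independent of $(p,\xi)$. All entropies are conditional on $\Theta$. Put $W_y=x-t\xi_y+\Theta$. For a $K^{3J}$-periodic partition $\pi$ of $\R^n$ define
$$
h(y,\pi,r)=H\big(\xi_y,t_r,\pi(W_y)\big).
$$
We write $h(y,z,r)$ when $\pi$ is the partition into $K^z$-cubes.

Since $\Theta$ is uniform, adding a function of $(\xi_y,t_r)$ to $W_y$ does not change $h$. For $y'\ge y$ we have
\begin{equation}\label{shear}
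W_{y'}+t_r(\xi_{y'}-\xi_y)=W_y+O(K^{r-y}).
\end{equation}
Suppose that $\pi$ lies between the partitions into $K^{z+1}$-cubes and $K^z$-cubes, and that $r\le y+z-L$. Then the left side of \eqref{shear} lies in the same cell of $\pi$ as $W_y$ with probability $1-O(K^{-L})$. Hence
\begin{equation}\label{cond}
h(y',\pi,r)-h(y,\pi,r)=H\big(\xi_{y'}\mid\xi_y,t_r,\pi(W_y)\big)+O(K^{-L/2}).
\end{equation}
We omit errors of this size, since only polynomially many in $J$ will be added up.

Given $z\ge0$ and an orthonormal basis $e_1,\dots,e_n$, we refine the $K^{z+1}$-cubes to the $K^z$-cubes one direction at a time. Let $\ell=K^zK_1^i$ with $0\le i<M$. The $\ell$-cubes in a $K_1\ell$-cube are indexed by digits $d\in\{0,\dots,K_1-1\}^n$. For $1\le a\le n$ let $\pi_{\ell,a}$ record the $K_1\ell$-cube and the integers $\lfloor d\cdot e_b\rfloor$ for $b>a$. Let $\pi_{\ell,0}$ record the $\ell$-cube. These partitions form a chain. The increments
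$$
\beta_{\ell,a}(y,r)=h(y,\pi_{\ell,a-1},r)-h(y,\pi_{\ell,a},r)
$$
lie in $[0,(1+\e)/M]$ and increase with $r$. By \eqref{cond}, they decrease with $y$ as long as $r\le y+z-L$.

\subsection{Saturation}

\begin{lemma}\label{lem-sat}
There is a set $\cE_0$ of $O(J^{6/5})$ pairs with the following property. Let $y<J$ and $r<2J$ be regular, with $(y,r)\notin\cE_0$ and $\chi_{y^+}(r)=1$ for some $y^+\ge y$ in $\mathcal Y$. Let $z\ge y$ and $r-y-z\in\{0,1\}$. Suppose that $V_y$ contains a unit vector $v\in\operatorname{span}(e_1,\dots,e_a)$ with $|v\cdot e_a|\ge\e$. Then, in the chain for $z$,
$$
\beta_{\ell,a}(y,y+z-L)\ge(1-O(\e))/M\qquad\text{for every }\ell .
$$
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $J\to\infty$ with $K$ fixed.

\emph{Step 1: independence.} Put $z_0=r+1-y$ and
$$
\cG=\big(\Theta,\xi_y,t_{r+1},[W_y]_{z_0+L}\big),\qquad s=t_{r+1-2L}-t_{r+1},\qquad\zeta=\xi_{y+2L}-\xi_y .
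$$
Let $W=W_y$ and $W'=W-(t-t_{r+1})\zeta=W_{y+2L}+t_{r+1}\zeta$. Write $A(y,r)=H(\zeta\mid\cG)$ and $B(y,r)=H(s\mid\cG)$. Both are $O(L)$. We have
\begin{align*}
I_1&:=I\big(\zeta;\,s,[W]_{z_0-L}\mid\cG\big)=A(y,r)-A(y,r-2L),\\
I_2&:=I\big(s;\,\zeta,[W']_{z_0-L}\mid\cG\big)=B(y,r)-B(y+2L,r).
\end{align*}
The second identity uses translation invariance and the fact that $[W']_{z_0+L}=[W]_{z_0+L}$ with probability $1-O(K^{-L})$. The first expression telescopes in $r$ and the second in $y$. So the sum of $I_1+I_2$ over all pairs is $O(JL^2)$. Let $\cE_0$ be the set of pairs with $I_1+I_2>J^{-1/10}$.

\emph{Step 2: invariance.} Let $\psi$ be the uniform density on $[0,K^z)^n$, and put $\|\mu\|=\|\mu*\psi\|_1$. This seminorm is translation invariant and is bounded by the total variation. Moving the mass of a probability measure by $o(K^z)$ changes it by $o(1)$ in this seminorm.

Let $\mu_s$ be the law of $W$ given $(\cG,s)$, and let $\mu'_\zeta$ be the law of $W'$ given $(\cG,\zeta)$. Write $\mu+g$ for the translate of $\mu$ by $g$. Since $W=W'+s\zeta+o(K^z)$, Pinsker's inequality and Step 1 give
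$$
\E\,\|\mu_s-(\mu'_\zeta+s\zeta)\|=o(1).
$$
As $I(s;\zeta\mid\cG)=o(1)$, this remains true when $s$ and $\zeta$ are drawn independently given $\cG$. Take conditionally independent copies $s,s',\zeta,\zeta'$ and use the estimate four times. We obtain
\begin{equation}\label{inv}
\E\,\big\|\mu_s-\big(\mu_s+(s-s')(\zeta-\zeta')\big)\big\|=o(1).
\end{equation}

\emph{Step 3: enough translations.} By \eqref{shear}, $\Theta$ and $\cB_{y^+}(r+1)$ determine $\cG$ up to $O(1)$ choices. When $y^+=\infty$ this uses $y\le r/2$. Since $\chi_{y^+}(r)=1$, \eqref{rare} shows that $t_r$ lies in a $\cG$-measurable set of three values with probability only $O(\e)$. Hence, outside atoms of $\cG$ of total probability $O(\e)$, every $s$ satisfies $|s-s'|\ge K^{r-3}$ with conditional probability at least $\frac12$.

Let $\Pi$ be the set of values of the digit $\theta_{y+1}$ that have probability at least $K^{-n-1}$ given $\cG$. The digit lies outside $\Pi$ with probability at most $1/K$. Given $\Theta$, the set $\Pi$ is determined by $(p,\xi_y)$, and under $\nu_0$ the digit is then uniform in $\Om_y$. So by \eqref{rare}, $\#(\Pi\cap\Om_y)\ge K^{-\e}\#\Om_y$ with probability $1-O(\e)$. On an atom of $\cG$ where this occurs, Lemma \ref{lem-step}(ii) gives
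$$
v=\sum_{i=0}^n\la_i(d_i-d_i')+O(1/K_1),\qquad d_i,d_i'\in\Pi,\quad|\la_i|\le1/K_1 .
$$

Now apply Markov's inequality to \eqref{inv}. For $(\cG,s)$ in an event of probability $1-O(\e)$, there are $s_i'$ with $|s-s_i'|\ge K^{r-3}$, and $\zeta_i,\zeta_i'$ with leading digits $d_i,d_i'$, such that $\mu_s$ is invariant up to $o(1)$ under each $g_i=(s-s_i')(\zeta_i-\zeta_i')$. Note that $|g_i|\lesssim K^{r-2-y}\le K^{z-1}$ and $K^{y+1}\zeta_i=d_i+O(1)$. So for each integer $0\le m<K_1$, the vector $m\ell v$ is within $O(\ell)$ of an integer combination $\tilde g_m$ of the $g_i$ with coefficients $O(K^5)$. Thus the average $\bar\mu$ of the measures $\mu_s+\tilde g_m$ satisfies $\|\bar\mu-\mu_s\|=o(1)$.

\emph{Step 4: entropy.} Let $F(\mu)=H_\mu(\pi_{\ell,a-1}\mid\pi_{\ell,a})$. This functional is concave. It is uniformly continuous in total variation, because each cell has $O(K_1)$ subcells. Convolution with $\psi$ changes it by $O(1/\ln K)$.

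For any $x_0$, the $K_1$ points $x_0+\tilde g_m$ meet $O(1)$ cells of $\pi_{\ell,a}$, and each cell of $\pi_{\ell,a-1}$ contains $O(1/\e)$ of them. By concavity, $F(\bar\mu*\psi)\ge\log K_1-\log(C/\e)$. Since $\log K_1=1/M$ and $K_1$ is large, it follows that $F(\mu_s)\ge(1-\e)/M$. Finally $\E F(\mu_s)=\beta_{\ell,a}(y,r+1-2L)\le\beta_{\ell,a}(y,y+z-L)$.
\end{proof}

\subsection{Counting}
Fix $\rho\le2J$ and let $r(y,z)=\min\{y+z-L,2z,\rho\}$. Put $a(y,z,r)=h(y+1,z,r)-h(y,z,r)$, and define
\begin{align*}
b(z)&=h(\infty,z,r(\infty,z))-h(\infty,z+1,r(\infty,z)),\\
\bar b(z)&=b(z)+\sum_{y\ge0}\big(a(y,z+1,r(y,z))-a(y,z,r(y,z))\big).
\end{align*}
Pass from $(y,r(y,z))$ to $(y+1,r(y,z))$, and then to $(y+1,r(y+1,z))$. The first move decreases each $\beta_{\ell,a}$, and the total decrease is the $y$-th term in $\bar b(z)$. The second move does not decrease any $\beta_{\ell,a}$. Therefore, for every choice of basis,
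\begin{equation}\label{transfer}
\bar b(z)\ge\sum_{\ell,a}\ \max_{0\le y\le\infty}\beta_{\ell,a}(y,r(y,z)).
\end{equation}
We also need two measures of time branching, both with values in $[0,1]$:
\begin{align*}
\tau(r)&=H\big(t_r\mid\xi,t_{r+1},[W_\infty]_{\lfloor r/2\rfloor+1}\big),\\
\tau_z(r)&=H\big(t_r\mid\xi_y,t_{r+1},[W_y]_z\big),\qquad y=r-z+L+1 .
\end{align*}

\begin{lemma}\label{lem-count}
For $\rho/2\le z\le\rho$,
$$
\E\log w(p)+\sum_{r<\rho}\tau(r)+\sum_{z'<z}\bar b(z')\le\al z+\sum_{z\le r<\rho}\tau_z(r)+O(L).
$$
\end{lemma}

\begin{proof}
Since $p$ is a lattice point, $h(y,0,r)=H(p,\xi_y)$ for $r\le0$. Forget alternately one digit of position and two digits of time, stopping the time at $\rho$. This gives
\begin{equation}\label{chain}
H(p,\xi)-h(\infty,z,\rho)=\sum_{r<\rho}\tau(r)+\sum_{z'<z}b(z').
\end{equation}
By \eqref{cond}, $a(y,z'+1,r(y,z'))\le a(y,z'+1,r(y,z'+1))$. So we can telescope in $z'$, and then in $y$:
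\begin{align*}
\sum_{z'<z}\big(\bar b(z')-b(z')\big)
&\le\sum_{y\ge0}\big(a(y,z,r(y,z))-a(y,0,r(y,0))\big)\\
&=h(\infty,z,\rho)-h(0,z,z-L)+\sum_{z-L\le r<\rho}\tau_z(r)-H(\xi\mid p).
\end{align*}
Add \eqref{chain}. The quantity $H(p)-h(0,z,z-L)$ is the entropy of $p$ given a set of diameter $O(K^z)$ that contains it. By Jensen's inequality and the hypothesis on $w$, it is at most $\al z-\E\log w(p)+O(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}
Consider the triples $(y,z,r)$ with $(y,r)\in\cE_0$ and $r-y-z\in\{0,1\}$. Call an integer \emph{bad} if it is not regular, or if it occurs in more than $J^{1/3}$ of these triples. There are $O(\e J)$ bad integers. Let $\cE$ consist of those triples that have no bad coordinate. Let $Y(r)$ be the largest $y\in\mathcal Y$ with $\chi_y(r)=1$. Put $Y(r)=-1$ if there is none, or if $r$ is bad.

If $\chi_y(r)=0$, then $t_r$ takes at most $K^\e$ values given $\cB_y(r+1)$. By \eqref{shear}, for $r$ not bad this gives
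\begin{equation}\label{small}
\tau(r)\le2\e\ \text{ if }r\notin\cT,\qquad
\tau_z(r)\le2\e\ \text{ if $\mathcal Y$ meets }(Y(r),r-z].
\end{equation}

\emph{The spaces $C_z$ and $D_y$.} Let $z<J$. Start a list with an orthonormal basis of $V_z^\perp$, which has $k_z=n-\dim V_z$ elements. As long as possible, append a unit vector that has distance at least $\e$ from the span of the list and belongs to some $V_y$ with $y$ not bad and $(y,z,r)$ linked. If $z$ is bad, append nothing. Let $C_z\subset V_z$ be the orthogonal complement of the final span. Orthonormalize the list in order and complete it to a basis. For the resulting chain put
$$
d_z=k_z-\sum_\ell\sum_{a\le k_z}\beta_{\ell,a}(\infty,2z),\qquad
q_z=\sum_\ell\sum_{a>k_z}\beta_{\ell,a}(\infty,2z).
$$
Then $-O(\e)\le d_z\le n$. Lemma \ref{lem-sat} applies to each appended vector. So when $2z<\rho$, \eqref{transfer} gives
\begin{equation}\label{low}
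\bar b(z)\ge n-\dim C_z-d_z-O(\e).
\end{equation}
For $z=\rho-1-y$ with $y<\lfloor\rho/2\rfloor$, run the same procedure from the empty list, using only triples with $r<\rho$. Let $D_y$ be the final span. Then
\begin{equation}\label{high}
\bar b(\rho-1-y)\ge\dim D_y-O(\e).
\end{equation}

\emph{The function $\La$.} Define
$$
\La(\rho)=\E\log w(p)+\sum_{r<\rho,\ r\in\cT}\tau(r)-\sum_{2z<\rho}(d_z)_+ .
$$
The bounds on $\La(0)$ and on the increments are clear. To bound $\La(2J)$ from below, fix $z<J$. Let $\Delta$ be the cell of $\theta_z$ containing $p$, let $V=V(\Om_z)$, and let $\iota$ be the $K^z$-cube of $V$ containing $P_V(x-t\xi_z)$. Put
$$
\cF_0=\big(\xi,t_{2z},[W_\infty]_{z+1}\big),\qquad\cF=(\cF_0,\Delta,\Om_z).
$$

Given $\cF$ and $\Theta$, the index $\iota$ and the $K^z$-cube of $P_VW_\infty$ determine each other up to $O(1)$ choices, by \eqref{shear}. Expand the entropy of the latter by the chain rule over the scales $\ell$, and condition each term further on the $K_1\ell$-cube of $W_\infty$. Inside that cube, the $\ell$-cube of $P_VW_\infty$ determines $\pi_{\ell,k_z}(W_\infty)$ up to $O(1)$ choices, because $V$ is within $1/K_1$ of $V_z$. Hence
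$$
H(\iota\mid\cF)\ge\sum_\ell H\big(\pi_{\ell,k_z}(W_\infty)\mid\pi_{\ell,n}(W_\infty),\cF\big)-O(1/\ln K_1).
$$
Replacing $\cF$ by $\cF_0$ turns the sum into $q_z$. By the chain rule, it increases the sum by at most $H(\Delta,\Om_z\mid\cF_0)=O(\e)$. Lemma \ref{lem-step}(i), (iii) and Jensen's inequality now give
\begin{equation}\label{onestep}
\E\log E_{\theta_z}(p)\le\E\log E_{\theta_{z+1}}(p)+\E\log\#\Om_z+\dim V_z-q_z+O(\e).
\end{equation}

At level $J$, divide $\{0\le t<R\}$ into the tubes on which $[x-t\xi]_J$ is constant. By local constancy and conservation of mass, the sum of $\sup E_{\theta_J}$ over all $\theta_J$ and all of their tubes is $O(K^{-nJ})$. So
$$
\E\log E_{\theta_J}(p)+h(\infty,J,2J)\le-nJ+O(1).
$$
Insert this and \eqref{onestep} in \eqref{gibbs}. Then use \eqref{chain} with $\rho=2J$ and $z=J$, together with $b(z)=k_z-d_z+q_z$. With \eqref{small}, the result is
$$
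\log S\le\E\log w(p)+\sum_{r<2J}\tau(r)-\sum_{z<J}d_z+O(\e J)\le\La(2J)+O(\e J).
$$

\emph{The inequalities.} Lemma \ref{lem-count} with $z=\rho-y_0$, combined with \eqref{low}, \eqref{high} and $\tau_z\le1$, gives the inequality in (c). With $\rho=2z$ it gives (b) with $\sum_{y<z}\tau_z(z+y)$ in place of $\#G_z$. This sum is always at most $z$.

By \eqref{small}, a term with $y>Y(z+y)$ is at most $2\e$, unless $z+y$ is bad or $y\le Y(z+y)+\lceil\e^2J\rceil$. Only $O(\e^2J^2)$ pairs $(y,z)$ are of this last kind. So for all but $O(\e J)$ values of $z$, the sum is at most $\#\{y<z:y\le Y(y+z)\}+O(\e J)$. For the excluded values of $z$ we reset $C_z=0$.

Finally, reset $V_y=C_y=0$ when $y$ is bad, and $D_y=\R^n$ when $\rho-1-y$ is bad. All of these changes affect the inequalities by $O(\e J)$. Statement (a) and the inclusion in (c) now hold by construction for triples with no bad coordinate, and trivially for the others. \qed

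\end{document}
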